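\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\sP}{\mathscr P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[The MSK model at every temperature]{Parisi formula, uniqueness and Gaussian fluctuations for non-convex multi-species Sherrington--Kirkpatrick models at every temperature}
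\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the multi-species Sherrington--Kirkpatrick (MSK) model and its mixed $p$-spin version in a non-zero external field. The temperature is arbitrary and the interaction may be indefinite, as in the bipartite model. First, we show that Guerra's bound survives without convexity: the Parisi functional bounds the free energy from above, up to the square of the defect in its stationarity equation. Second, we show that the free energy is the smallest stationary value of the Parisi functional, and that exactly one stationary point attains it. The free energy has a locally Lipschitz gradient in the parameters, so there is no first-order phase transition. Finally, we prove a central limit theorem for the free energy, with an explicit positive variance. Dey and Wu had obtained this theorem at high temperature. The proofs rest on a new inequality: in an external field the one-spin term of the Parisi functional, which can fail to be convex in the order parameter, is convex in its logarithm.
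\end{abstract}

\maketitle

\section{Introduction and Main Results}

In the multi-species Sherrington--Kirkpatrick (MSK) model of \cite{BCMT}, each of $N$ Ising spins belongs to one of $m$ species. The variance of a coupling is read from an $m\times m$ matrix $\Delta^2$, according to the species of its endpoints. If $\Delta^2$ is positive-definite, the theory is parallel to that of the SK model \cite{Gue,Tal06,AC1}: the free energy is the minimum of the Parisi functional \cite{BCMT,Pan15}, and the minimizer is unique \cite{CIM1}. If $\Delta^2$ is indefinite, as for the bipartite model and for deep Boltzmann machines, the remainder in Guerra's interpolation has no sign and this formula is false.

Dey and Wu \cite{DW} treated general $\Delta^2$ at high temperature. They proved that the free energy converges to its replica symmetric value and that, in an external field, it has Gaussian fluctuations. They observed that in the indefinite case this value can be taken at a saddle point of the Parisi functional. They asked for a modified Parisi formula, and whether Guerra's interpolation can be adapted to the whole replica symmetric regime.

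Much is now known about the limit itself. Mourrat \cite{Mou1,Mou2} proved a one-sided bound by a Hamilton--Jacobi equation. H.-B.~Chen and Mourrat \cite{CM,HBC} showed that the limit, if it exists, is the value of the Parisi functional at some stationary point. H.-B.~Chen, Issa and Mourrat \cite{CIM2} identified the limit in zero field, using a convexity property that fails in an external field. Boursier and Mourrat \cite{BM} identified it in an external field, as an optimum over the magnetizations and over a space of martingales; see also \cite{Ho2,CHI}. These works do not say which stationary point is the right one in an external field. They also leave open whether two phases can coexist. If they could, the free energy would behave like the maximum of two Gaussian variables, and a central limit theorem should fail. At low temperature such a theorem was proved for one species and even interactions by W.-K.~Chen, Dey and Panchenko \cite{CDP}, whose proof uses convexity through the Guerra--Talagrand bound.

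We answer these questions in a non-zero external field, for every temperature and every $\Delta^2$.
\begin{enumerate}
\item We adapt Guerra's interpolation to indefinite interactions. Every stationary point of the Parisi functional gives an upper bound on the free energy; see Theorem~\ref{thm:guerra}.
\item The free energy is the smallest stationary value, and a unique order parameter attains it. There is no first-order transition. See Theorems~\ref{thm:parisi} and~\ref{thm:smooth}.
\item The free energy satisfies a central limit theorem, whose variance is determined by this order parameter; see Theorem~\ref{thm:clt}.
\end{enumerate}

\subsection{MSK model}
Let $I_1,\dots,I_m$ be a partition of $\{1,\dots,N\}$ with $|I_s|/N\to\lambda_s>0$. For $\sigma,\sigma'\in\R^N$, the overlap vector $R=(R_s)_{s\le m}$ is given by
\[
R_s(\sigma,\sigma')=\frac1{|I_s|}\sum_{i\in I_s}\sigma_i\sigma_i'.
\]
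Let $H_N$ be a centered Gaussian field on $\{-1,1\}^N$ such that, uniformly in $\sigma,\sigma'$,
\begin{equation}\label{eq:cov}
\E H_N(\sigma)H_N(\sigma')=N\xi(R(\sigma,\sigma'))+o(N).
\end{equation}
For $h\in\R^m$ put
\[
Z_N=\sum_{\sigma}\exp\Big(H_N(\sigma)+\sum_sh_s\sum_{i\in I_s}\sigma_i\Big),\qquad F_N=\frac1N\log Z_N.
\]

\begin{ass}\label{ass}
The function $\xi$ is a polynomial on $\R^m$ with non-negative coefficients, $\xi(0)=0$, and every variable appears in $\xi$. Moreover $h_s\neq0$ for every $s$.
\end{ass}

This assumption is in force throughout. The MSK model has $H_N(\sigma)=\beta N^{-1/2}\sum_{i<j}g_{ij}\sigma_i\sigma_j$, with independent centered Gaussian couplings of variance $\Delta^2_{st}$ for $i\in I_s$ and $j\in I_t$. It corresponds to
\[
\xi(x)=\frac{\beta^2}2\sum_{s,t}\Delta^2_{st}\lambda_s\lambda_tx_sx_t .
\]

\subsection{Related results in MSK model}
A \emph{path} is a bounded, non-decreasing, right-continuous function on $[0,1)$ with values in $[0,\infty)^m$. A \emph{scalar path} has values in $[0,\infty)$. We use the weighted products
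\[
a\cdot b=\sum_s\lambda_sa_sb_s,\qquad \la p,q\ra=\int_0^1p(u)\cdot q(u)\,du,\qquad\|p\|^2=\la p,p\ra,
\]
and the corresponding gradient $\nabla\xi=(\lambda_s^{-1}\partial_s\xi)_{s\le m}$.

For a scalar path $q\le T$, let $\zeta_q(\tau)=\mathrm{Leb}\{u:q(u)\le\tau\}$ be its distribution function, and let $\Phi_q$ solve the Parisi equation
\begin{equation}\label{eq:pde}
\partial_\tau\Phi_q+\tfrac12\big(\partial_x^2\Phi_q+\zeta_q(\tau)(\partial_x\Phi_q)^2-1\big)=0,\qquad\Phi_q(T,x)=\log\cosh x .
\end{equation}
With this normalization $\Phi_q$ does not depend on $T$. For $h\in\R$ put
\[
\Gamma_{q,h}(\tau)=\E\,\partial_x\Phi_q(\tau,Y_\tau)^2,\qquad dY_\tau=\zeta_q(\tau)\partial_x\Phi_q(\tau,Y_\tau)\,d\tau+dB_\tau,\quad Y_0=h,
\]
where $B$ is a Brownian motion. The one-spin functional of a path $q$ and its gradient are
\[
\psi(q)=-2\sum_s\lambda_s\Phi_{q_s}(0,h_s),\qquad\nabla\psi(q)(u)=\big(\Gamma_{q_s,h_s}(q_s(u))\big)_{s\le m}.
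\]
Let $A=\log2+\xi(\one)/2$. The \emph{Parisi functional} of a path $p$ with values in $[0,1]^m$ is
\[
\sP(p)=A-\tfrac12\cJ(p,\nabla\xi(p)),\qquad\text{where}\quad\cJ(p,q)=\psi(q)-\la p,q\ra+\int_0^1\xi(p(u))\,du .
\]
We call $p$ \emph{stationary} if $p=\nabla\psi(\nabla\xi(p))$.

\begin{thm}[\cite{BM,HBC}]\label{thm:known}
There is a stationary path $p$ such that $\lim_N\E F_N=\sP(p)$.
\end{thm}

Indeed, the enriched free energy converges by \cite[Theorem~1.2 and the display following it]{BM}, so \cite[Theorem~1.2]{HBC} applies. In the latter take $t=1/2$, the null path, and the spin measures $(e^{h_s}\delta_1+e^{-h_s}\delta_{-1})/2$. The critical point there is $(\nabla\xi(p)/2,(\lambda_sp_s)_s)$ in our notation.

We also need the normalized moments
\[
\cF_N(\gamma)=\frac1{\gamma N}\log\E Z_N^\gamma\quad(\gamma\neq0),\qquad\cF_N(0)=\E F_N.
\]
Since $\log Z_N$ is a convex Lipschitz function of a standard Gaussian vector, the following is a special case of a theorem of W.-K.~Chen.

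\begin{thm}[{\cite[Theorem~1]{WKC}}]\label{thm:wkc}
The function $\cF_N$ is convex on $\R$.
\end{thm}

\subsection{Statement of the main results}
For indefinite $\Delta^2$, the inequality $\lim_N\E F_N\le\sP(p)$ can fail. Our first result bounds the failure by the square of the defect in the stationarity equation.

\begin{thm}[Guerra's bound without convexity]\label{thm:guerra}
For every $\eps>0$ there is $C<\infty$ such that every path $p$ with values in $[\eps,1]^m$ satisfies
\[
\limsup_{N\to\infty}\E F_N\le\sP(p)+C\,\big\|p-\nabla\psi(\nabla\xi(p))\big\|^2 .
\]
\end{thm}

\begin{thm}[Parisi formula and uniqueness]\label{thm:parisi}
We have
\[
P:=\lim_{N\to\infty}\E F_N=\min\{\sP(p):p\text{ is stationary}\},
\]
and exactly one stationary path $p^*$ attains the minimum.
\end{thm}

It follows that $P$ is also the minimum of the right side in Theorem~\ref{thm:guerra}, for small $\eps$. We write $q^*=\nabla\xi(p^*)$ and $\mu_s=\partial_x\Phi_{q_s^*}(0,h_s)$. Note that $\mu_s\ne0$.

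\begin{thm}[No first-order transition]\label{thm:smooth}
Fix the set of monomials of $\xi$. As a function of their positive coefficients and of $h\in(\R\setminus\{0\})^m$, the limit $P$ is differentiable with a locally Lipschitz gradient. Under the averaged Gibbs measure, the magnetization $R_s(\sigma,\one)$ converges in probability to $\mu_s$.
\end{thm}

Let $p_\circ=p^*(0)$ and $q_\circ=q^*(0)$. With $z$ a standard Gaussian variable, define
\begin{equation}\label{eq:V}
V=\sum_s\lambda_s\Var\Phi_{q_s^*}\big(q_{\circ,s},\,h_s+z\sqrt{q_{\circ,s}}\big)-p_\circ\cdot q_\circ+\xi(p_\circ).
\end{equation}

\begin{thm}[CLT for the free energy]\label{thm:clt}
We have $V\ge\xi(\mu_1^2,\dots,\mu_m^2)>0$ and
\[
\sqrt N\,(F_N-\E F_N)\Rightarrow\mathrm N(0,V),
\]
with convergence of all moments. More generally, for every sequence of non-zero numbers $\gamma_N\to0$,
\begin{equation}\label{eq:mgf}
\frac1{N\gamma_N^2}\log\E\exp\big(\gamma_N(\log Z_N-\E\log Z_N)\big)\longrightarrow\frac V2 .
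\end{equation}
\end{thm}

By the G\"artner--Ellis theorem, \eqref{eq:mgf} also gives Gaussian moderate deviations of $\log Z_N$ on all scales between $\sqrt N$ and $N$.

\begin{ex}
Consider the MSK model, and let $\Lambda=\operatorname{diag}(\lambda_s)$. A constant path $p$ is stationary exactly when
\[
p_s=\E\tanh^2\big(h_s+\beta z\sqrt{(\Delta^2\Lambda p)_s}\big),\qquad s\le m,
\]
and then $\sP(p)$ is the replica symmetric value. By Theorem~\ref{thm:parisi} this value is always an upper bound, even where it is a saddle value. Whenever it equals the free energy, uniqueness gives $p^*=p$, and
\[
V=\sum_s\lambda_s\Var\log\cosh\big(h_s+\beta z\sqrt{(\Delta^2\Lambda p)_s}\big)-\frac{\beta^2}2p^{\mathsf T}\Lambda\Delta^2\Lambda p .
\]
This is the variance found in \cite{DW} for small $\beta$. It is therefore valid in the entire replica symmetric phase, including its boundary.
\end{ex}

The idea behind the proofs is a change of coordinates. A polynomial with non-negative coefficients is always a convex function of $\log p$. We show that $\psi$ is a convex function of $\log q$. In the variable $q$ itself, $\psi$ is convex for $h=0$ \cite{CIM2,Ho1} but not for large $h$ \cite[Section~6]{Mou1}. The remaining term $\la p,q\ra$ of $\cJ$ is constant once the product $r=pq$ is fixed. Thus every stationary point minimizes $\cJ$ among the pairs with the same product. We turn this into a bound on the free energy by an interpolation whose trial path is optimized at each time.

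\subsection{Notations}
\begin{enumerate}
\item Products, quotients, logarithms and inequalities of vectors and paths are coordinatewise. A path is \emph{in $[a,b]$} if all its coordinates take values in $[a,b]$.
\item For $\alpha\in[0,1)$ we also use paths defined on $[\alpha,1)$. For these, $\int$, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $[\alpha,1)$. We write $\psi^\alpha(q)$ and $\nabla\psi^\alpha(q)$ for the values of $\psi$ and $\nabla\psi$ at the extension of $q$ by zero, and $\cJ^\alpha(p,q)=\psi^\alpha(q)-\la p,q\ra+\int\xi(p)$.
\item The positive constants $c,C$ do not depend on $N$, and may change from line to line unless they have been fixed.
\end{enumerate}

\subsection{Roadmap}
Section~\ref{sec:convex} proves the convexity of $\psi$ in $\log q$. Section~\ref{sec:interp} develops the interpolation and proves Theorem~\ref{thm:guerra}. Theorems~\ref{thm:parisi} and~\ref{thm:smooth} are proved in Section~\ref{sec:unique}, and Theorem~\ref{thm:clt} in Section~\ref{sec:clt}. Section~\ref{sec:disc} lists further questions.

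\section{Convexity in logarithmic coordinates}\label{sec:convex}

Until Proposition~\ref{prop:convex}, paths are scalar and bounded by $T$, and $h$ ranges over a compact subset of $\R\setminus\{0\}$. Constants depend only on $T$ and on this set. The function $\phi=\partial_x\Phi_q$ solves
\begin{equation}\label{eq:phi}
\phi_\tau+\tfrac12\phi_{xx}+\zeta\phi\phi_x=0,\qquad\phi(T,x)=\tanh x,
\end{equation}
with $\zeta=\zeta_q$. We use the following standard facts; see \cite{AC1,AC2,JT}, \cite[Chapter~14]{Tal11} and \cite[Section~5]{CM}.

\begin{lem}\label{lem:pde}
\begin{enumerate}
\item[(i)] The function $\phi$ is odd in $x$ and has bounded $x$-derivatives of all orders. Moreover $|\phi|\le1$, $\phi_x\le1$, and $ce^{-2|x|}\le\phi_x\le Ce^{-2|x|}$.
\item[(ii)] In the supremum norm, $\Phi_q$, $\phi$ and $\Gamma_{q,h}$ are Lipschitz functions of $(q,h)\in L^1\times\R$.
\item[(iii)] On $[0,T]$ we have $c\le\Gamma_{q,h}\le1$ and $c\le\Gamma_{q,h}'\le1$.
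\item[(iv)] Along segments of paths, the derivative of $q\mapsto-2\Phi_q(0,h)$ in the direction $\delta q$ is $\int\Gamma_{q,h}(q(u))\,\delta q(u)\,du$.
\item[(v)] $\Phi_q(0,h)$ is a strictly convex function of $\zeta_q$.
\end{enumerate}
\end{lem}

Item (v) is the theorem of Auffinger and Chen \cite{AC1}. The exponential bounds in (i) follow from the Feynman--Kac formula
\[
\phi_x(\tau,x)=\E\Big[\cosh^{-2}(Y_T)\exp\int_\tau^T\zeta(\tau')\phi_x(\tau',Y_{\tau'})\,d\tau'\ \Big|\ Y_\tau=x\Big].
\]
They imply (iii), because $\Gamma_{q,h}(0)=\phi(0,h)^2$ and $\Gamma_{q,h}'(\tau)=\E\phi_x(\tau,Y_\tau)^2$.

In the next two lemmas $q$ is a step path, so all equations hold classically on finitely many time intervals. Fix $\tau_0\le T$, and let $f$ solve
\begin{equation}\label{eq:f}
f_\tau+\tfrac12f_{xx}+\zeta\phi f_x=0\quad(\tau\le\tau_0),\qquad f(\tau_0,\cdot)=\phi(\tau_0,\cdot)^2 .
\end{equation}
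Then $f(0,h)=\Gamma_{q,h}(\tau_0)$. The function $f$ is even and non-negative. The maximum principle and the Feynman--Kac formula, applied to $f_x$, give $0\le f_x\le Ce^{-2x}$ for $x\ge0$.

The first lemma is a monotonicity property of the kind used in \cite{Pan05}.

\begin{lem}\label{lem:compare}
Define $\tilde\phi$ and $\tilde f$ by \eqref{eq:phi} and \eqref{eq:f}, with a step function $\tilde\zeta\ge\zeta$ in place of $\zeta$, and with $\tilde\phi(T,x)=\tanh(\kappa x)$ for some $\kappa\ge1$. Then $\tilde f\ge f$.
\end{lem}

\begin{proof}
The odd function $d=\tilde\phi-\phi$ satisfies
\[
d_\tau+\tfrac12d_{xx}+\tilde\zeta\tilde\phi\,d_x+\tilde\zeta\phi_x\,d=-(\tilde\zeta-\zeta)\phi\phi_x\le0\qquad\text{for }x>0,
\]
and $d(T,x)\ge0$ there. Hence $\tilde\phi\ge\phi\ge0$ for $x\ge0$. It follows that, on the whole line,
\[
\big(\partial_\tau+\tfrac12\partial_x^2+\tilde\zeta\tilde\phi\,\partial_x\big)(\tilde f-f)=-(\tilde\zeta\tilde\phi-\zeta\phi)f_x\le0,
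\]
and that $\tilde f\ge f$ at time $\tau_0$. The maximum principle finishes the proof.
\end{proof}

The second lemma says that $f(0,h)/h^2$ decreases in $|h|$. This is what compensates for the external field.

\begin{lem}\label{lem:field}
We have $2f(0,h)-hf_x(0,h)\ge c$.
\end{lem}

\begin{proof}
By symmetry assume $h>0$. We will use the following fact twice. Suppose that $v\ge0$ and $v_\tau+\frac12v_{xx}+av_x\le0$ on $[\tau_1,\tau_2]\times(0,\infty)$, where $|a|\le1+1/x$ and $\tau_2-\tau_1\le T$. If $J'\subset(0,\infty)$ is a compact interval whose interior contains the compact set $J$, then
\begin{equation}\label{eq:spread}
\min_Jv(\tau_1,\cdot)\ge c(T,J,J')\min_{J'}v(\tau_2,\cdot).
\end{equation}
Indeed, $v$ is a non-negative supermartingale along the diffusion with drift $a$ stopped on leaving $J'$. By Girsanov's theorem, this diffusion stays in $J'$ with probability bounded below.

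Let $v=-\phi_{xx}$. It is odd, it is positive for $x>0$ at time $T$, and it solves
\[
v_\tau+\tfrac12v_{xx}+\zeta\phi v_x=-3\zeta\phi_xv .
\]
Hence $v\ge0$ for $x\ge0$. By \eqref{eq:spread}, $v$ has a positive lower bound on each compact subset of $(0,\infty)$, uniformly in $\tau$ and $q$. The same then holds for
\[
\phi-x\phi_x=\int_0^xy\,v(\tau,y)\,dy,
\]
and therefore for $\phi$.

Now put $g=2f-xf_x$. Differentiating \eqref{eq:f} and using $f_{xx}=(f_x-g_x)/x$, we find
\[
g_\tau+\tfrac12g_{xx}+\Big(\zeta\phi-\frac1x\Big)g_x=-\frac{f_x}x-\zeta(\phi-x\phi_x)f_x\le0\qquad\text{for }x>0 .
\]
We have $g(\tau,0)\ge0$, $g(\tau,x)\ge-Cxe^{-2x}$, and $g(\tau_0,\cdot)=2\phi(\phi-x\phi_x)\ge0$. The weak maximum principle gives $g\ge0$; the singular drift is harmless because there is no term of order zero. Since $g(\tau_0,\cdot)$ has a positive lower bound on compact subsets of $(0,\infty)$, \eqref{eq:spread} gives $g(0,h)\ge c$.
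\end{proof}

\begin{prop}\label{prop:convex}
Let $0<\eps<T$. There is $c>0$ such that, for all $\alpha\in[0,1)$ and all paths $q,q'$ on $[\alpha,1)$ in $[\eps,T]$,
\begin{equation}\label{eq:convex}
\psi^\alpha(q')\ge\psi^\alpha(q)+\big\la q\,\nabla\psi^\alpha(q),\log(q'/q)\big\ra+c\,\|\log(q'/q)\|^2 .
\end{equation}
The constant is uniform for $h$ in compact subsets of $(\R\setminus\{0\})^m$.
\end{prop}

\begin{proof}
It suffices to treat one species. By Lemma~\ref{lem:pde} we may assume that $q$ and $q'$ are step paths with strictly increasing values, on a common partition with cell lengths $w_1,\dots,w_k$. Geometric interpolation preserves these properties and the range $[\eps,T]$.

Regard $\psi^\alpha$ as a smooth function of $\theta_l=\log q_l$. Its first derivatives are $w_lq_lp_l$, where $p_l=p_l(q)=\Gamma_{q,h}(q_l)$. Let $(A_{lj})$ be its Hessian. Increasing $q_j$ decreases $\zeta_q$, so Lemma~\ref{lem:compare} gives $A_{lj}\le0$ for $j\neq l$.

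To find the row sums, replace $q$ by $\kappa^2q$ with $\kappa\ge1$. In the variables $(\tau/\kappa^2,x/\kappa)$, the equations \eqref{eq:phi} and \eqref{eq:f} for this path have coefficient $\kappa\zeta_q$ and terminal condition $\tanh(\kappa x)$. Lemma~\ref{lem:compare} with $\tau_0=q_l$ therefore gives
\[
p_l(\kappa^2q)\ge f(0,h/\kappa),
\]
with equality at $\kappa=1$. Multiplying by $w_l\kappa^2q_l$ and differentiating in $\kappa^2$ at $1$, we obtain
\[
\sum_jA_{lj}\ge w_lq_l\Big(f(0,h)-\frac h2f_x(0,h)\Big)\ge c\,\eps w_l
\]
by Lemma~\ref{lem:field}. Consequently, for every $e\in\R^k$,
\[
\sum_{l,j}A_{lj}e_le_j=\sum_l\Big(\sum_jA_{lj}\Big)e_l^2-\sum_{l<j}A_{lj}(e_l-e_j)^2\ge c\,\eps\sum_lw_le_l^2 .
\]
Taylor's formula gives \eqref{eq:convex}.
\end{proof}

Each monomial is the exponential of a linear function of $\log p$. So for positive paths we have the companion inequality
\begin{equation}\label{eq:xiconvex}
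\int\xi(p')\ge\int\xi(p)+\big\la p\,\nabla\xi(p),\log(p'/p)\big\ra .
\end{equation}

\section{Interpolation without convexity}\label{sec:interp}

Fix $T\ge2$ with $\nabla\xi(2,\dots,2)\le T/2$, and fix $\alpha\in[0,1)$ and $\eps\in(0,1)$. Let $r$ and $\bar p$ be paths on $[\alpha,1)$ in $[\eps,T]$. For $a\in\R$ and $c\ge0$, consider
\[
K(p)=a-\la r,\one+\log p\ra+c\,\|\log(p/\bar p)\|^2 .
\]
Here $p$ need not be monotone. We call $K$ a \emph{minorant} if
\begin{equation}\label{eq:minorant}
\psi^\alpha(q)\ge K(r/q)+\la r,\one\ra\qquad\text{for every path $q$ in }[\eps/2,T].
\end{equation}

\begin{prop}\label{prop:bound}
If $K$ is a minorant, then
\[
\limsup_{N\to\infty}\cF_N(\alpha)\le A-\frac12\inf\Big\{\int\xi(p)+K(p):\ p\text{ is a path in }[\eps/T,2]\Big\}.
\]
\end{prop}

In the proof we may assume $c>0$. Indeed, if $c=0$, we can add a small multiple of $\|\log(p/\bar p)\|^2$ and lower $a$ by a small amount.

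By Gaussian interpolation, the error term in \eqref{eq:cov} does not affect $\limsup_N\cF_N(\gamma)$ for any fixed $\gamma$, so we drop it when bounding this quantity. We also do not distinguish $|I_s|/N$ from $\lambda_s$. The difference adds only terms that tend to zero uniformly as $N\to\infty$.

The idea of optimizing the trial path against a smooth test function is due to Mourrat \cite{Mou1,Mou2}, who uses ultrametricity at the optimum. Arguments without ultrametricity appear in \cite{AL,BM,Ho2}. We give a self-contained version which also applies to negative moments.

\subsection{The test function}
Let $k$ be a large integer. Put $\zeta_1=\max(\alpha,1/k)$, $w=(1-\zeta_1)/k$ and $\zeta_l=\zeta_1+(l-1)w$, so that $\zeta_{k+1}=1$. A \emph{step path} will now be a path on $[\zeta_1,1)$ with a constant value $q_l$ on each cell $[\zeta_l,\zeta_{l+1})$. For step paths all integrals, including those in $K$, are over $[\zeta_1,1)$, and $\psi$ stands for $\psi^{\zeta_1}$. Extending a step path to $[\alpha,1)$ by its first value changes each quantity in \eqref{eq:minorant} and in Proposition~\ref{prop:bound} by $O(1/k)$.

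We write $o(1)$ for errors that vanish when first $N\to\infty$ and then $k\to\infty$. Constants depending on $k$ carry the subscript $k$.

Let $\cA$ be the set of step paths in $[\eps/T,2]$. For $t\in[0,1]$ and a step path $q$ in $[0,T]$, define
\begin{equation}\label{eq:U}
U(t,q)=\min_{p\in\cA}\Big\{\la p,q\ra+t\int\xi(p)+K(p)\Big\}.
\end{equation}
In the variable $\log p$, the set $\cA$ is compact and convex and the objective is strongly convex. So the minimizer $p=p(t,q)$ is unique and continuous. Hence $U$ is $C^1$, with
\begin{equation}\label{eq:dU}
\nabla_qU=p,\qquad\partial_tU=\int\xi(p).
\end{equation}

\begin{lem}\label{lem:initial}
For every step path $q$ in $[0,T]$ there is a step path $q'$ in $[\eps/2,T]$ such that
\[
\psi(q)-U(0,q)\ge\big[\psi(q')-K(r/q')-\la r,\one\ra\big]+c_0\|q-q'\|^2-o(1).
\]
Here $c_0>0$ does not depend on $k$, and the error is uniform in $q$. In particular, $U(0,q)\le\psi(q)+o(1)$ if $K$ is a minorant.
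\end{lem}

\begin{proof}
Let $\hat r$ be the step path of the cell averages of $r$. Let $p$ minimize $\la p,q\ra-\la\hat r,\log p\ra$ among step paths in $(0,2]$, and put $q'=\hat r/p$. The first-order condition is
\begin{equation}\label{eq:foc}
\la p'-p,q-q'\ra\ge0\qquad\text{for all step paths $p'$ in }[0,2].
\end{equation}

We check, one species at a time, that $q'$ is a path. If $p_l=p_{l+1}$, then $q'_l\le q'_{l+1}$ because $\hat r$ is monotone. If $p_l<p_{l+1}$, we can raise $p_l$ or lower $p_{l+1}$ in \eqref{eq:foc}, and so $q'_l\le q_l\le q_{l+1}\le q'_{l+1}$. Similarly, either $q'_k\le q_k$ or $p_k=2$. Thus $q'$ is a step path in $[\eps/2,T]$, and $p=\hat r/q'$ belongs to $\cA$.

Let $q^\rho=q'+\rho(q-q')$ for $\rho\in[0,1]$. By Lemma~\ref{lem:pde}(iii), if $c_0$ is small, then
\[
p'=\big(\nabla\psi(q^\rho)-2c_0q^\rho\big)+2c_0q'
\]
is a step path in $[0,2]$. Inserting it in \eqref{eq:foc} and integrating over $\rho$ gives
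\[
\psi(q)\ge\psi(q')+\la p,q-q'\ra+c_0\|q-q'\|^2 .
\]
On the other hand,
\[
U(0,q)\le\la p,q\ra+K(p)=\la p,q-q'\ra+\la r,\one\ra+K(\hat r/q').
\]
Subtract the two inequalities and use $\|\hat r-r\|=o(1)$.
\end{proof}

\subsection{The interpolating system}
Let $\cB$ be the set of step paths in $[0,T/2]$, and let $\delta=k^{-2}$. For $b\in\cB$ and $x\in[\delta,2\delta]^{k\times m}$ put
\[
a_l=(1-t)(b_l-b_{l-1})+x_l\quad(1\le l\le k),\qquad b_0=0,\qquad a_0=y_t .
\]
Here $y_t\in[0,T/2]^m$ is a piecewise linear function of $t$ with $y_1=0$. With independent standard Gaussian vectors $z_0,\dots,z_k\in\R^N$, let
\[
H(\sigma)=\sqrt tH_N(\sigma)+\sum_s\sum_{i\in I_s}\Big(h_s+\sum_{l=0}^k\sqrt{a_{l,s}}\,z_{l,i}\Big)\sigma_i-\frac N2\Big(t\xi(\one)+\sum_{l=0}^ka_l\cdot\one\Big).
\]
Define
\[
X_k=\log\Big(2^{-N}\sum_\sigma e^{H(\sigma)}\Big),\qquad X_{l-1}=\frac1{\zeta_l}\log\E_le^{\zeta_lX_l}\quad(1\le l\le k),
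\]
where $\E_l$ integrates $z_l$. There are two versions of this construction.
\begin{itemize}
\item[(I)] We take $y_t=0$, and $\E_1$ also integrates $H_N$. Then $X_0$ is deterministic, and the symbol $\omega$ below can be ignored.
\item[(II)] The pair $\omega=(H_N,z_0)$ is not integrated, and $X_0$ depends on it. This version is used in Section~\ref{sec:negative}.
\end{itemize}

Given $(\omega,b,x)$, let $\bE$ be the expectation over $\sigma$ and the integrated Gaussian variables, with density
\begin{equation}\label{eq:density}
2^{-N}e^{H(\sigma)-X_k}\prod_{l=1}^ke^{\zeta_l(X_l-X_{l-1})}=2^{-N}\exp\Big(H(\sigma)-w\sum_{l=1}^kX_l-\zeta_1X_0\Big).
\end{equation}
Let $\cG_l$ be generated by the variables that $\E_1,\dots,\E_l$ integrate, and let $\cG_{k+1}$ also contain $\sigma$. Put
\[
M_l=\bE[\sigma\mid\cG_l],\qquad\pi_l=\bE R(M_l,M_l)=\bE R(\sigma,M_l).
\]
The vector $M_l$ is the gradient of $X_l$ in the external field. Since $(M_l)$ is a martingale, $\pi=(\pi_l)_{1\le l\le k}$ is a step path in $[0,1]$, and $\pi_{k+1}=\one$. Let $R^l$ be the overlap of two copies of $\sigma$ that are conditionally independent given $\cG_l$.

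The trial path is $q=y_t+(1-t)b$. We write $p=p(t,q)$, and define
\[
G(t,b,x)=\frac2NX_0+U(t,q),\qquad S_t=\frac1{\sqrt N}\log\int e^{\sqrt NG(t,b,x)}\,db\,dx,
\]
with the Lebesgue measure normalized to have mass one. In version (II) we fix $\gamma<0$ and put
\[
\Xi_t=\frac2{\gamma N}\log\E e^{\gamma NS_t/2}.
\]
Let $\nu_t$ denote the following average. In version (II), first draw $\omega$ from its Gaussian law weighted by $e^{\gamma NS_t/2}$. Then draw $(b,x)$ with density proportional to $e^{\sqrt NG}$, and finally apply $\bE$.

We recall the Gaussian computation behind Guerra's bound \cite{Gue}, \cite[Chapter~14]{Tal11}. Suppose that a log-partition function is passed through nested operations $X\mapsto\kappa_i^{-1}\log\E e^{\kappa_iX}$, with $i=0$ outermost and $i=n$ innermost, and put $\kappa_{n+1}=1$. Consider a Gaussian field with covariance $NC_t(R)$, integrated at step $j$ and compensated by $-NC_t(\one)/2$. Its contribution to the $t$-derivative is
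\[
-\frac N2\sum_{i=j}^n(\kappa_{i+1}-\kappa_i)\times\big(\text{mean of $\partial_tC_t(R)$ for two replicas sharing steps $0,\dots,i$}\big).
\]
This identity requires no sign or order condition on the exponents. It gives first
\begin{equation}\label{eq:da}
\frac2N\frac{\partial X_0}{\partial a_{l,s}}=-\lambda_sw\sum_{j=l}^k\pi_{j,s}\quad(l\ge1),\qquad\text{and so}\quad\nabla_bG=(1-t)(p-\pi).
\end{equation}
The integral over $(b,x)$ is one more step, with exponent $2/\sqrt N$. Hence, with
\[
D=\int\xi(p)-w\sum_{l=1}^k\bE\xi(R^l)+\la\pi-p,b-\dot y_t\ra,
\]
the same identity and \eqref{eq:dU} give
\begin{align}
S_t'&=\nu_t(D)&&\text{in version (I)},\label{eq:dI}\\
\Xi_t'&=\nu_t(D)+\gamma\,\nu_t\big(\xi(R^0)+\dot y_t\cdot R^0\big)+O(\zeta_1+N^{-1/2})&&\text{in version (II)}.\label{eq:dII}
\end{align}
Here $R^0$ is the overlap of two replicas that share only $\omega$.

By \eqref{eq:da}, $G$ is Lipschitz in $(b,x)$, uniformly in $N$, $t$ and $\omega$. Also the mean of $G$ under the density proportional to $e^{\sqrt NG}$ is at least $S_t$, by Jensen's inequality. Therefore
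\begin{equation}\label{eq:laplace}
0\le\max_{b,x}G-S_t\le\frac{C_k\log N}{\sqrt N},\qquad\nu_t\big(\max_{b,x}G-G\big)\le\frac{C_k\log N}{\sqrt N}.
\end{equation}

\subsection{Control of the overlaps}
The results of this subsection hold in both versions.

\begin{lem}\label{lem:identity}
There is $e_N=e_N(t,\omega,b,x)\ge0$, with $\nu_t(e_N)\le C_kN^{-1/4}$, such that the following holds. For $1\le l\le k+1$ and every bounded function $f$ of $\sigma$ and of the $\cG_{l-1}$-measurable variables,
\[
\big|\bE\,f\,(R_s(\sigma,M_l)-\pi_{l,s})\big|\le e_N\|f\|_\infty .
\]
\end{lem}

\begin{proof}
For $l=k+1$ the left side vanishes. For $1\le j\le k$, let $W_{j,s}=R_s(z_j,\sigma)$. If $j\ge l$, Gaussian integration by parts in $z_j$ against \eqref{eq:density} gives
\[
\bE fW_{j,s}=\sqrt{a_{j,s}}\;\bE f\Big(1-w\sum_{i=j}^kR_s(\sigma,M_i)\Big).
\]
Apply this also with $f=1$, divide by $\sqrt{a_{j,s}}$, and subtract the cases $j=l$ and $j=l+1$; for $l=k$ only the first is needed. This proves the inequality with $e_N=C_k\sum_{j,s}(\Var_{\bE}W_{j,s})^{1/2}$.

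It remains to bound the variance of $W=W_{j,s}$. Apart from its deterministic compensation, $H$ is affine in $\sqrt{a_{j,s}}$. Without this compensation, the second derivative of $X_0$ in $\sqrt{a_{j,s}}$ is thus
\[
|I_s|^2\sum_{i=1}^{k+1}\zeta_i\,\bE\big(\bE[W\mid\cG_i]-\bE[W\mid\cG_{i-1}]\big)^2\ge\zeta_1|I_s|^2\Var_{\bE}W .
\]
Let primes denote derivatives in $x_{j,s}$. Since $a_{j,s}\ge\delta$, this and \eqref{eq:da} give
\[
G''\ge c_kN\Var_{\bE}W-C_k,\qquad|G'|\le1 .
\]
Condition on $\omega$, $b$ and the other coordinates of $x$. The density $\varrho\propto e^{\sqrt NG}$ of $x_{j,s}$ on $[\delta,2\delta]$ is then at most $C_k\sqrt N$. Hence
\[
\int G''\varrho=\big[G'\varrho\big]_\delta^{2\delta}-\sqrt N\int(G')^2\varrho\le C_k\sqrt N,
\]
and so $\nu_t(\Var_{\bE}W)\le C_kN^{-1/2}$.
\end{proof}

\begin{lem}\label{lem:D}
There is $v\in\cB$, depending on $(t,\omega,b,x)$, such that
\[
D\le\la p-\pi,v+\dot y_t-b\ra+C(k^{-1}+e_N).
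\]
\end{lem}

\begin{proof}
Fix $l\le k$, and apply Lemma~\ref{lem:identity} at level $l+1$ to $f=R_s(\sigma,M_l)-\pi_{l+1,s}$. By the Cauchy--Schwarz inequality,
\[
\bE f^2\le2e_N-\bE fR_s(\sigma,M_{l+1}-M_l)\le2e_N+(\bE f^2)^{1/2}(\pi_{l+1,s}-\pi_{l,s})^{1/2}.
\]
So $R_s(\sigma,M_l)$ has variance at most $\pi_{l+1,s}-\pi_{l,s}+4e_N$. The same is true of its conditional expectation $R_s(M_l,M_l)$. Both have mean $\pi_{l,s}$.

The kernel $\xi(R(\cdot,\cdot))$ on $\R^N$ is positive semi-definite, by the Schur product theorem. Test it against the difference between the law of $\sigma$ given $\cG_l$ and the point mass at $M_l$. With Taylor's formula at $\pi_l$, this gives
\begin{align*}
\bE\xi(R^l)&\ge2\bE\xi(R(\sigma,M_l))-\bE\xi(R(M_l,M_l))\\
&\ge\xi(\pi_l)-C\sum_s(\pi_{l+1,s}-\pi_{l,s})-Ce_N .
\end{align*}
Multiply by $w\le1/k$ and sum over $l$. The errors telescope, and
\[
D\le\int\xi(p)-\int\xi(\pi)+\la\pi-p,b-\dot y_t\ra+C(k^{-1}+e_N).
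\]
Finally, $\int\xi(p)-\int\xi(\pi)=\la p-\pi,v\ra$ for $v=\int_0^1\nabla\xi(\pi+\rho(p-\pi))\,d\rho$. Since $p$ and $\pi$ are step paths in $[0,2]$, and $\xi$ has non-negative coefficients, we have $v\in\cB$.
\end{proof}

\begin{lem}\label{lem:defect}
Let $d=\max_{b'\in\cB}\la p-\pi,b'-b\ra\ge0$. For fixed $k$ and $t<1$, we have $\nu_t(d)\to0$ as $N\to\infty$.
\end{lem}

\begin{proof}
Without its compensation, $X_0$ is jointly convex in the variables $\sqrt{a_{l,s}}$ with $l\ge1$, because all $\zeta_l$ are positive. By \eqref{eq:da} and $a_{l,s}\ge\delta$, the Hessian of $X_0/N$ in $b$ is therefore at least $-C_k$. Also $U$ is $C^1$ on a compact set. Hence, for $b'\in\cB$ and $\rho\in(0,1)$,
\[
\max_{b,x}G\ge G(t,b+\rho(b'-b),x)\ge G(t,b,x)+\rho(1-t)\la p-\pi,b'-b\ra-\rho\,\vartheta_k(\rho),
\]
where $\vartheta_k(\rho)\to0$ as $\rho\to0$, and $\vartheta_k$ does not depend on $N$ or $\omega$. Maximize over $b'$ and use \eqref{eq:laplace}. Then let $N\to\infty$ and $\rho\to0$.
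\end{proof}

\subsection{Proof of Proposition~\ref{prop:bound}}
We use version (I). By \eqref{eq:dI} and Lemma~\ref{lem:D}, $S_t'\le\nu_t(d)+o(1)$. Lemma~\ref{lem:defect} and dominated convergence give $S_t\le S_0+o(1)$, uniformly in $t$.

By \eqref{eq:da}, replacing $x$ by $0$ changes $X_0/N$ by $O(1/k)$. At $t=0$ the spins decouple, and the recursion for $X_0$ is the Cole--Hopf solution of \eqref{eq:pde}. So Lemma~\ref{lem:initial} gives
\[
G(0,b,x)=-\psi(b)+U(0,b)+o(1)\le o(1).
\]
With \eqref{eq:laplace} we conclude that, in version (I),
\begin{equation}\label{eq:apriori}
\frac2NX_0+U(t,(1-t)b)\le o(1)\qquad\text{uniformly in }t,b,x .
\end{equation}
At $t=1$ we have $X_0/N=\cF_N(\zeta_1)-A+o(1)$. Also $U(1,0)$ is at least the infimum in the proposition, minus $o(1)$. Since $\cF_N(\alpha)\le\cF_N(\zeta_1)$, the proof is complete. \qed

\subsection{Proof of Theorem~\ref{thm:guerra}}
The theorem is the case $\alpha=0$, $\bar q=\nabla\xi(\bar p)$ of the following statement.

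\begin{cor}\label{cor:defect}
Let $\bar p$ be a path on $[\alpha,1)$ in $[\eps,1]$, and let $\bar q$ be one in $[\eps,T]$. Then
\[
\limsup_{N\to\infty}\cF_N(\alpha)\le A-\tfrac12\cJ^\alpha(\bar p,\bar q)+C\|\bar p-\nabla\psi^\alpha(\bar q)\|^2+C\|\bar q-\nabla\xi(\bar p)\|^2 .
\]
The constant depends only on $\eps$, $T$ and a compact subset of $(\R\setminus\{0\})^m$ containing $h$.
\end{cor}

\begin{proof}
Let $r=\bar p\bar q$, which is a path in $[\eps^2,T]$, and let
\[
K(p)=\psi^\alpha(\bar q)-C\|\bar p-\nabla\psi^\alpha(\bar q)\|^2-\la r,\one+\log(p/\bar p)\ra+c\|\log(p/\bar p)\|^2 .
\]
For $p=r/q$ we have $\log(p/\bar p)=-\log(q/\bar q)$. By Proposition~\ref{prop:convex} and Young's inequality, $K$ is therefore a minorant if $c>0$ is small and $C$ is large. By \eqref{eq:xiconvex}, with $\theta=\log(p/\bar p)$,
\[
\int\xi(p)+K(p)\ge\cJ^\alpha(\bar p,\bar q)-C\|\bar p-\nabla\psi^\alpha(\bar q)\|^2+\big\la\bar p\,(\nabla\xi(\bar p)-\bar q),\theta\big\ra+c\|\theta\|^2 .
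\]
Minimize over $\theta$, and apply Proposition~\ref{prop:bound} with $\eps^2$ in place of $\eps$.
\end{proof}

\section{Parisi formula and uniqueness of $p^*$}\label{sec:unique}

\subsection{Proof of Theorem~\ref{thm:parisi}}
By Lemma~\ref{lem:pde}(iii), there is $\eps>0$ such that $p$, $\nabla\xi(p)$ and $p\nabla\xi(p)$ are all at least $\eps$ for every stationary path $p$. This $\eps$ is locally uniform in $(\xi,h)$. Theorem~\ref{thm:guerra} gives $P\le\sP(p)$ for all stationary $p$, and Theorem~\ref{thm:known} gives equality for one of them.

For uniqueness we combine Lemma~\ref{lem:pde}(v) with a rearrangement, in the spirit of the convex case \cite{CIM1}. Here the object to be mixed is the law of the product $pq$.

Suppose that $p^1\neq p^2$ are stationary and that $\sP(p^1)=\sP(p^2)=P$. Put $q^i=\nabla\xi(p^i)$ and $r^i=p^iq^i$. Then $q^1\neq q^2$, since $p^i=\nabla\psi(q^i)$. Let $r_s$ be the scalar path whose law under Lebesgue measure is the average of the laws of $r^1_s$ and $r^2_s$. The increasing maps
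\[
\iota_s^1(u)=\tfrac12\big(u+\mathrm{Leb}\{r_s^2<r_s^1(u)\}\big),\qquad\iota_s^2(u)=\tfrac12\big(u+\mathrm{Leb}\{r_s^1\le r_s^2(u)\}\big)
\]
merge two copies of $[0,1)$ in the order of the values of $r^1_s$ and $r^2_s$. Thus $r_s\circ\iota_s^i=r_s^i$ almost everywhere, and the average of the two image measures is Lebesgue measure.

For a path $q$, let $q^{(i)}$ be the path equal almost everywhere to $(q_s\circ\iota_s^i)_s$. The law of $q_s$ is the average of the laws of $q^{(1)}_s$ and $q^{(2)}_s$, and
\[
\la r,\log q\ra=\tfrac12\sum_i\la r^i,\log q^{(i)}\ra .
\]
By Lemma~\ref{lem:pde}(v), $\psi(q)\ge\frac12\sum_i\psi(q^{(i)})$, with equality only if $q^{(1)}=q^{(2)}$. With $c$ from Proposition~\ref{prop:convex}, the quantity
\[
\psi(q)-\tfrac12\sum_i\psi(q^{(i)})+\tfrac c2\sum_i\|\log(q^{(i)}/q^i)\|^2
\]
is therefore a continuous and strictly positive function of the pair $(q^{(1)},q^{(2)})$. Pairs of paths in $[\eps/2,T]$ form a compact subset of $L^2$, so it is at least some $\delta_0>0$. Proposition~\ref{prop:convex} now gives, for every path $q$ in $[\eps/2,T]$,
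\[
\psi(q)\ge\delta_0+\tfrac12\sum_i\big[\psi(q^i)-\la r^i,\log q^i\ra\big]+\la r,\log q\ra .
\]
Since $\la r,\log r\ra=\frac12\sum_i\la r^i,\log r^i\ra$, this says that
\[
K(p)=\delta_0+\tfrac12\sum_i\big[\psi(q^i)+\la r^i,\log p^i\ra\big]-\la r,\one+\log p\ra
\]
is a minorant for $\alpha=0$.

Let $p$ be a path in $[\eps/T,2]$. The average of the joint laws of $p^{(1)}$ and $p^{(2)}$ has the same marginals as the joint law of $p$. Among the couplings of given marginals on $[0,\infty)$, the monotone one maximizes the mean of every monomial. Together with \eqref{eq:xiconvex}, this gives
\[
\int\xi(p)\ge\tfrac12\sum_i\int\xi(p^{(i)})\ge\tfrac12\sum_i\Big[\int\xi(p^i)-\la r^i,\log p^i\ra\Big]+\la r,\log p\ra .
\]
Hence $\int\xi(p)+K(p)\ge\delta_0+\frac12\sum_i\cJ(p^i,q^i)$. Proposition~\ref{prop:bound} yields $P\le P-\delta_0/2$, a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:smooth}}
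Let $(\tilde\xi,\tilde h)$ be at a small distance $\rho$ from $(\xi,h)$. Apply Corollary~\ref{cor:defect} to the model $(\tilde\xi,\tilde h)$, with $\alpha=0$ and the pair $(p^*,q^*)$ of the model $(\xi,h)$. Both defects are $O(\rho)$, by Lemma~\ref{lem:pde}(ii). Therefore
\[
P(\tilde\xi,\tilde h)\le P(\xi,h)+\frac12\Big[(\tilde\xi-\xi)(\one)-\int(\tilde\xi-\xi)(p^*)\Big]+\mu\cdot(\tilde h-h)+C\rho^2,
\]
with $C$ locally uniform. So $P$ is locally semiconcave. It is also jointly convex in $h$ and the square roots of the coefficients of $\xi$, since the Hamiltonian can be taken linear in these variables. A function that is both locally semiconcave and locally semiconvex has a locally Lipschitz gradient. The display identifies $\partial P/\partial h_s=\lambda_s\mu_s$.

For $\eta,\rho>0$, the Gibbs probability of $\{R_s(\sigma,\one)\ge\mu_s+\eta\}$ is at most
\[
\exp\big(NF_N(h_s+\rho)-NF_N(h_s)-\rho|I_s|(\mu_s+\eta)\big).
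\]
If $\rho$ is small, this tends to zero in probability, by Gaussian concentration of $F_N$. The lower tail is treated in the same way. \qed

\section{Fluctuations of the free energy}\label{sec:clt}

We deduce Theorem~\ref{thm:clt} from Theorem~\ref{thm:wkc} and the following estimate. In \cite{AL}, Theorem~\ref{thm:wkc} is used in a related way to pass from moments to variance bounds for the SK model.

\begin{prop}\label{prop:moments}
As $\gamma\to0$ from either side,
\[
\limsup_{N\to\infty}\cF_N(\gamma)\le P+\frac{\gamma V}2+o(|\gamma|).
\]
\end{prop}

For $y\in[0,T]^m$ put
\[
\mathcal V(y)=\sum_s\lambda_s\int_0^{y_s}\Gamma_{q_s^*,h_s}(\tau)\,d\tau .
\]
Since $\zeta_{q_s^*}=0$ on $[0,q_{\circ,s})$, It\^o's formula gives
\begin{equation}\label{eq:ito}
\mathcal V(y)=\sum_s\lambda_s\Var\Phi_{q_s^*}(y_s,h_s+z\sqrt{y_s})\qquad\text{for }y\le q_\circ .
\end{equation}
In particular $V=\mathcal V(q_\circ)+\xi(p_\circ)-p_\circ\cdot q_\circ$.

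\subsection{Positive moments}
Apply Corollary~\ref{cor:defect} with $\alpha=\gamma>0$ to the restrictions of $p^*$ and $q^*$ to $[\gamma,1)$. The second defect vanishes, and the first is $O(\gamma)$ by Lemma~\ref{lem:pde}(ii). Lowering $q^*$ linearly to $0$ on $[0,\gamma)$, and using Lemma~\ref{lem:pde}(ii) and (iv), we get
\[
\cJ^\gamma(p^*,q^*)=\cJ(p^*,q^*)-\int_0^\gamma\big[\mathcal V(q^*(u))+\xi(p^*(u))-p^*(u)\cdot q^*(u)\big]du+O(\gamma^2).
\]
By right-continuity the integral is $\gamma V+o(\gamma)$. This proves Proposition~\ref{prop:moments} for $\gamma>0$.

\subsection{Negative moments}\label{sec:negative}
Let $\gamma<0$, $\alpha=0$ and $r=p^*q^*$, so that $\zeta_1=1/k$. Put
\[
K_c(p)=\psi(q^*)-\la r,\one+\log(p/p^*)\ra+c\,\|\log(p/p^*)\|^2 .
\]
By Proposition~\ref{prop:convex}, we can fix $c>0$ such that $K_{2c}$ is a minorant. Let $U$ and $\tilde U$ be the test functions \eqref{eq:U} for $K_c$ and $K_{2c}$. Fix $\eta\in(0,1)$. We run version (II) of the interpolation, with the test function $U$ and with
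\[
y_t=(1-\eta-t)_+\,q_\circ .
\]
Below, $C$ does not depend on $N$, $k$, $\gamma$ or $\eta$.

Two new difficulties arise for $t<1-\eta$. The function $v+\dot y_t=v-q_\circ$ in Lemma~\ref{lem:D} may take negative values, so it need not belong to $\cB$. Also, \eqref{eq:dII} contains the overlap $R^0$, which we do not know to be concentrated. We treat these after estimating the initial value.

\begin{lem}\label{lem:start}
For small $|\gamma|$, we have $\Xi_0\le\gamma\mathcal V(y_0)+C\gamma^2+o(1)$.
\end{lem}

\begin{proof}
Write $y=y_0$ and $q=y+b$, and extend $q$ by zero on $[0,\zeta_1)$. Put
\[
\chi_{q,s}(z)=\Phi_{q_s}(y_s,h_s+z\sqrt{y_s})-y_s/2,
\]
and define $\chi_s^*$ in the same way from $q^*$. These functions are uniformly Lipschitz in $z$, and $\|\chi_{q,s}-\chi_s^*\|_\infty\le C\|q-q^*\|+o(1)$. Jensen's inequality gives $\E\chi_{q,s}\le\Phi_{q_s}(0,h_s)$. At $t=0$,
\[
\frac{X_0}N=\frac1N\sum_s\sum_{i\in I_s}\chi_{q,s}(z_{0,i})+O(1/k).
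\]

Let $Q$ be the product law under which $z_{0,i}$, for $i\in I_s$, is a standard Gaussian variable weighted by $e^{\gamma\chi_s^*}$. By \eqref{eq:ito}, its relative entropy divided by $N$ converges to $\gamma^2\mathcal V(y)/2+O(|\gamma|^3)$. Moreover
\[
\E_Q\chi_{q,s}=\E\chi_{q,s}+\gamma\Cov(\chi_{q,s},\chi_s^*)+O(\gamma^2).
\]
We apply the Gibbs variational principle, and then the law of large numbers under $Q$, which is uniform over the compact set $\cB$. This gives
\begin{align*}
\Xi_0&\le\E_Q\max_{b,x}G(0,b,x)+|\gamma|\mathcal V(y)+C\gamma^2+o(1)\\
&\le\max_{b}\big\{U(0,q)-\psi(q)+C|\gamma|\,\|q-q^*\|\big\}+(2\gamma+|\gamma|)\mathcal V(y)+C\gamma^2+o(1).
\end{align*}
Since $K_{2c}$ is a minorant, the bracket in Lemma~\ref{lem:initial} for $K=K_c$ is at least $c\|\log(q'/q^*)\|^2-o(1)$. That lemma therefore gives $\psi(q)-U(0,q)\ge\|q-q^*\|^2/C-o(1)$. So the last maximum is at most $C\gamma^2+o(1)$.
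\end{proof}

\begin{lem}\label{lem:local}
For every $C_1$ there is $C_2$ with the following property. If $\Xi_t\ge-C_1|\gamma|$, then
\[
\|p-p^*\|^2\le C_2|\gamma|+o(1)
\]
outside an event whose $\nu_t$-probability tends to zero as $N\to\infty$.
\end{lem}

\begin{proof}
Let $\theta=\log(p/p^*)$. By strong convexity, the objective in \eqref{eq:U} at another point $p^*e^{\theta'}$ of $\cA$ is at least $U+c\|\theta'-\theta\|^2$. Hence
\[
\tilde U(t,q)-U(t,q)\ge c\inf_{\theta'}\big(\|\theta'-\theta\|^2+\|\theta'\|^2\big)=\frac c2\|\theta\|^2 .
\]
By Jensen's inequality, $\E X_0\le\zeta_1^{-1}\log\E e^{\zeta_1X_0}$. The right side is the quantity $X_0$ of version (I) for the same trial path $q$, because $z_0$ and $z_1$ merge into one field. Here $q=(1-t)b'$ for a step path $b'$ in $[0,T]$. The proof of \eqref{eq:apriori} is unchanged if $\cB$ is enlarged to all such paths. Applying it to $\tilde U$, we find that $\bar G=\E G$ satisfies
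\begin{equation}\label{eq:slack}
\bar G(t,b,x)\le-\frac c2\|\theta\|^2+o(1).
\end{equation}

As functions of the Gaussian vector $\omega$, both $G$ and $S_t$ are $CN^{-1/2}$-Lipschitz. Let $\Omega=\max_{b,x}|G-\bar G|$. Gaussian concentration and a finite net in $(b,x)$ give
\[
\mathbb P(\Omega>\rho)\le C_{k,\rho}e^{-N\rho^2/C},\qquad\E\Omega\to0 .
\]
The density of $\omega$ under $\nu_t$ has second moment at most $e^{C\gamma^2N}$. By the Cauchy--Schwarz inequality, $\nu_t(\Omega>C|\gamma|)\to0$ for a suitable $C$.

Since $\gamma<0$, we have $\max\bar G\ge\E S_t-\E\Omega\ge\Xi_t-o(1)$. By \eqref{eq:laplace}, with $\nu_t$-probability tending to one,
\[
\bar G(t,b,x)\ge\max\bar G-2\Omega-o(1)\ge-(C_1+C)|\gamma|-o(1).
\]
Comparison with \eqref{eq:slack} proves the lemma.
\end{proof}

The next lemma is deterministic. It shows that near $p^*$ the constraint $b\ge0$ has no effect. Let $d^*$ be defined like $d$, but with $b'$ ranging over all non-decreasing step functions with values in $[-T/2,T/2]^m$.

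\begin{lem}\label{lem:constraint}
There is $\eps_0=\eps_0(\eta)>0$ such that the following holds for all large $k$. Let $t\le1-\eta$, let $b\in\cB$, and let $\pi$ be any step path in $[0,1]$. Suppose that $p=p(t,y_t+(1-t)b)$ satisfies $\|p-p^*\|\le\eps_0$, and that $d=0$. Then $d^*=0$ and $\pi_1\le p_\circ+\eta\one$.
\end{lem}

\begin{proof}
Let $\eta'\in(0,\eta)$, and choose $u_0\in(0,1/3)$ with $p^*(3u_0)\le p_\circ+\frac12\eta'\one$. Take $k\ge1/u_0$. On $[\zeta_1,2u_0]$, the path $p$ is at most its average over $[2u_0,3u_0]$. So, if $\eps_0$ is small, then $p\le p_\circ+\eta'\one$ on $[\zeta_1,2u_0]$. Using the Cauchy--Schwarz inequality for longer intervals, and decreasing $\eps_0$, we obtain
\begin{equation}\label{eq:average}
p_1\le p_\circ+\eta'\one,\qquad\frac1{u-\zeta_1}\int_{\zeta_1}^u(p-p^*)_+\le\eta'\one\quad\text{for all }u\in(\zeta_1,1].
\end{equation}

Fix a species $s$, and put $p_{k+1,s}=2$ and $\pi_{k+1,s}=1$. We claim that $b_{l,s}=0$ implies $p_{l,s}=p_{l+1,s}$. Otherwise we may multiply $p_s$ on the first $l$ cells by a number slightly larger than $1$ without leaving $\cA$. On these cells $q_s=(1-\eta-t)q_{\circ,s}$, so minimality in \eqref{eq:U} gives
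\[
\int_{\zeta_1}^{\zeta_{l+1}}\Big[p_s\big((1-\eta-t)q_{\circ,s}+t(\nabla\xi(p))_s\big)-r_s+2c\log\frac{p_s}{p_s^*}\Big]du\ge0 .
\]
The integrand is Lipschitz and non-decreasing in every coordinate of $p$. At $p=p^*$ it is at most $-\eta p_{\circ,s}q_{\circ,s}$. By \eqref{eq:average}, its average is at most $-\eta p_{\circ,s}q_{\circ,s}+C\eta'$. This is negative for small $\eta'$, which proves the claim.

Let $j\in\{0,\dots,k\}$ be the number of cells on which $b_s=0$. If $j<k$, we can lower $b_{j+1,s}$ within $\cB$, so $d=0$ gives $\pi_{j+1,s}\le p_{j+1,s}$. For $j=k$ this holds by our convention. By the claim and the monotonicity of $\pi$,
\begin{equation}\label{eq:order}
\pi_{l,s}\le\pi_{j+1,s}\le p_{j+1,s}=p_{l,s}\qquad\text{for all }l\le j+1 .
\end{equation}
In particular $\pi_1\le p_1\le p_\circ+\eta\one$.

Finally, let $b'$ be admissible for $d^*$, and put $b^\rho=b+\rho(b'-b)$. Its positive part $b^\rho_+$ belongs to $\cB$. For small $\rho>0$, its negative part $b^\rho_-\ge0$ is supported where $b=0$. Thus, by $d=0$ and \eqref{eq:order},
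\[
\rho\la p-\pi,b'-b\ra=\la p-\pi,b_+^\rho-b\ra-\la p-\pi,b_-^\rho\ra\le0 .\qedhere
\]
\end{proof}

For $R^0$ we will need only an upper bound on its size.

\begin{lem}\label{lem:outer}
For every $a\ge0$ and every species $s$,
\[
\nu_t\big((|R_s^0|-a)_+^2\big)\le\nu_t\big((\pi_{1,s}-a)_+\big)+C_kN^{-1/4}.
\]
\end{lem}

\begin{proof}
For $e\in\R^N$, let $\partial_e$ be the derivative in the external field in the direction $e$. As in the proof of Lemma~\ref{lem:identity},
\[
\partial_e^2X_1\ge\zeta_1\Var_{\bE}(e^{\mathsf T}\sigma\mid\cG_1).
\]
Under $\bE$, the vector $z_1$ has density proportional to $\exp(\zeta_1X_1-|z_1|^2/2)$. If $e$ is supported on $I_s$, the Fisher information of this density in the direction $e$ equals $|e|^2-\zeta_1a_{1,s}\bE\partial_e^2X_1$. This quantity is non-negative, and therefore
\[
\bE R_s(\sigma-M_1,e)^2\le C_k/N\qquad\text{for every fixed }e\in[-1,1]^N .
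\]

Mark the second replica by a prime, and put $\tilde R=R_s(M_1,M_1')$. The replicas are independent given $\omega$, so the last bound gives $\nu_t((R_s^0-\tilde R)^2)\le C_k/N$. Let $f(x)=(|x|-a)_+$, and let $\approx$ denote equality up to $C_kN^{-1/4}$. Then
\begin{align*}
\nu_t\big(f(R_s^0)|R_s^0|\big)&\approx\nu_t\big(f(\tilde R)|\tilde R|\big)\le\nu_t\big(f(\tilde R)R_s(M_1,M_1)\big)=\nu_t\big(f(\tilde R)R_s(\sigma,M_1)\big)\\
&\approx\nu_t\big(f(R_s^0)R_s(\sigma,M_1)\big)\approx\nu_t\big(f(R_s^0)\pi_{1,s}\big).
\end{align*}
The inequality uses $2|\tilde R|\le R_s(M_1,M_1)+R_s(M_1',M_1')$ and the symmetry of the replicas. The last step is Lemma~\ref{lem:identity} with $l=1$, conditionally on the second replica. Subtract $a\,\nu_t(f(R_s^0))$ and use $0\le f\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moments} for $\gamma<0$]
For $e_1,\dots,e_n\in[-1,1]$, induction gives $1-\prod_je_j\le\sum_j(1-e_j)$. Applied to each monomial, this shows that on the box $\prod_s[-p_{\circ,s},p_{\circ,s}]$ the function $\xi$ lies above its tangent plane at the corner $p_\circ$. Hence, for $R\in[-1,1]^m$,
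\begin{equation}\label{eq:corner}
\xi(R)-q_\circ\cdot R\ge\xi(p_\circ)-q_\circ\cdot p_\circ-C\sum_s(|R_s|-p_{\circ,s})_+ .
\end{equation}
Put
\[
\ell(t)=\gamma\big[\mathcal V(y_0)+t(\xi(p_\circ)-p_\circ\cdot q_\circ)\big].
\]
Then $|\ell(t)|\le C_1|\gamma|$ for some $C_1$. We bound the growth of $(\Xi_t-\ell(t))_+$. Take $|\gamma|$ so small that $C_2|\gamma|<\eps_0(\eta)^2/2$, and take $k$ large.

Fix $t<1-\eta$, and let $N\to\infty$ along those values for which $\Xi_t>\ell(t)$. By Lemmas~\ref{lem:local} and~\ref{lem:defect}, we have $\|p-p^*\|\le\eps_0$ with $\nu_t$-probability tending to one, and $d\to0$ in probability. The pairs $(b,\pi)$ with $\|p-p^*\|\le\eps_0$ form a compact set, on which $d$ and $d^*$ are continuous. So Lemma~\ref{lem:constraint} implies that $d^*$ and $(\pi_{1,s}-p_{\circ,s}-\eta)_+$ tend to zero in probability.

The function $v-q_\circ$ is admissible for $d^*$, so Lemma~\ref{lem:D} gives $\nu_t(D)\le o(1)$. Lemma~\ref{lem:outer} gives $\nu_t((|R_s^0|-p_{\circ,s})_+)\le\eta+o(1)$. By \eqref{eq:dII}, \eqref{eq:corner} and $\gamma<0$,
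\[
\Xi_t'-\ell'(t)\le C\eta|\gamma|+o(1).
\]

For $1-\eta<t<1$ we have $\dot y_t=0$. Lemmas~\ref{lem:D} and~\ref{lem:defect} then apply directly, and give $\Xi_t'-\ell'(t)\le C|\gamma|+o(1)$.

The derivatives $\Xi_t'$ are uniformly bounded, and the errors that remain after $N\to\infty$ are uniform in $t$. Integrating by Fatou's lemma, and using Lemma~\ref{lem:start}, we obtain
\[
\Xi_1\le\ell(1)+C\eta|\gamma|+C\gamma^2+o(1)\le\gamma V+C\eta|\gamma|+C\gamma^2+o(1).
\]
At $t=1$ we have $X_0/N=F_N-A+O(1/k)$ for every $\omega$. Also $U(1,0)\ge\cJ(p^*,q^*)-o(1)$ by \eqref{eq:xiconvex}. Hence $\Xi_1\ge2(\cF_N(\gamma)-P)-o(1)$. Since $\eta$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:clt}}
The left side of \eqref{eq:mgf} equals $(\cF_N(\gamma_N)-\cF_N(0))/\gamma_N$. Fix $\gamma>0$. By Theorem~\ref{thm:wkc}, for large $N$,
\[
\frac{\cF_N(0)-\cF_N(-\gamma)}\gamma\le\frac{\cF_N(\gamma_N)-\cF_N(0)}{\gamma_N}\le\frac{\cF_N(\gamma)-\cF_N(0)}\gamma .
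\]
Let $N\to\infty$ and then $\gamma\to0$. Since $\cF_N(0)\to P$, Proposition~\ref{prop:moments} gives \eqref{eq:mgf}. Taking $\gamma_N=\theta/\sqrt N$, we get
\[
\E e^{\theta\sqrt N(F_N-\E F_N)}\to e^{\theta^2V/2}\qquad\text{for every }\theta\in\R .
\]
This implies convergence in law and convergence of all moments.

It remains to bound $V$ from below. Write $H_N$ as a linear function of a standard Gaussian vector $g$. Projection onto linear functions of $g$ gives
\[
\Var(\log Z_N)\ge|\E\nabla_g\log Z_N|^2=N\,\E\xi(R(\sigma,\sigma'))+o(N),
\]
where $\sigma$ and $\sigma'$ are independent samples from the averaged Gibbs measure. Let $M\in\R^N$ equal $\mu_s$ on $I_s$. Positive semi-definiteness, as in Lemma~\ref{lem:D}, gives
\[
\E\xi(R(\sigma,\sigma'))\ge2\E\xi(R(\sigma,M))-\xi(R(M,M)).
\]
By Theorem~\ref{thm:smooth}, the right side converges to $\xi(\mu_1^2,\dots,\mu_m^2)>0$. \qed

\section{Discussions and Further Questions}\label{sec:disc}

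\begin{itemize}
\item Theorem~\ref{thm:clt} is centered at $\E F_N$. To center it at $P$, as is done at high temperature in \cite{DW}, one needs $\E F_N-P=o(N^{-1/2})$. Our argument gives no rate.
\item Assumption~\ref{ass} keeps all stationary paths away from zero, where logarithmic coordinates degenerate. We do not treat vanishing fields. For the MSK model with $h=0$, the fluctuations are expected to be of smaller order.
\item Does the law of the overlap vector converge to the law of $p^*$, without any perturbation of the Hamiltonian? Does disorder chaos hold? For one species, chaos is the main input of the proof in \cite{CDP}, whereas our proof does not use it.
\item By \eqref{eq:dU}, the test function $U$ is a classical solution of the discretized Hamilton--Jacobi equation of \cite{Mou1,Mou2}. We expect Proposition~\ref{prop:convex} to identify the enriched Ising free energy with the viscosity solution, without the magnetization constraint of \cite{BM}. We have not carried this out.
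\item Our constants are not uniform as $\beta\to\infty$. A central limit theorem for the ground state energy would require a zero-temperature version of Proposition~\ref{prop:convex}.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AL} P.~M.~Aronow and P.~Lopatto, \emph{Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model}, arXiv:2609.09103.
\bibitem{AC1} A.~Auffinger and W.-K.~Chen, \emph{The Parisi formula has a unique minimizer}, Comm. Math. Phys. 335 (2015).
\bibitem{AC2} A.~Auffinger and W.-K.~Chen, \emph{On properties of Parisi measures}, Probab. Theory Related Fields 161 (2015).
\bibitem{BCMT} A.~Barra, P.~Contucci, E.~Mingione and D.~Tantari, \emph{Multi-species mean field spin glasses. Rigorous results}, Ann. Henri Poincar\'e 16 (2015).
\bibitem{BM} J.~Boursier and J.-C.~Mourrat, \emph{Free energy of non-convex multi-species Ising spin glasses with external fields}, arXiv:2610.18350.
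\bibitem{HBC} H.-B.~Chen, \emph{On free energy of non-convex multi-species spin glasses}, arXiv:2411.13342.
\bibitem{CHI} H.-B.~Chen, F.-H.~Ho and V.~Issa, \emph{Free energy of non-convex vector spin glasses}, arXiv:2610.18744.
\bibitem{CIM1} H.-B.~Chen, V.~Issa and J.-C.~Mourrat, \emph{The convex structure of the Parisi formula for multi-species spin glasses}, preprint (2025).
\bibitem{CIM2} H.-B.~Chen, V.~Issa and J.-C.~Mourrat, \emph{Free energy of non-convex multi-species spin glasses with centered Ising spins}, arXiv:2606.16636.
\bibitem{CM} H.-B.~Chen and J.-C.~Mourrat, \emph{On the free energy of vector spin glasses with non-convex interactions}, arXiv:2311.08980.
\bibitem{WKC} W.-K.~Chen, \emph{A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses}, arXiv:2311.08351.
\bibitem{CDP} W.-K.~Chen, P.~Dey and D.~Panchenko, \emph{Fluctuations of the free energy in the mixed $p$-spin models with external field}, Probab. Theory Related Fields 168 (2017).
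\bibitem{DW} P.~S.~Dey and Q.~Wu, \emph{Fluctuation results for multi-species Sherrington--Kirkpatrick model in the replica symmetric regime}, arXiv:2012.13381.
\bibitem{Gue} F.~Guerra, \emph{Broken replica symmetry bounds in the mean field spin glass model}, Comm. Math. Phys. 233 (2003).
\bibitem{Ho1} F.-H.~Ho, \emph{A concavity theorem for the Parisi PDE}, arXiv:2606.15432.
\bibitem{Ho2} F.-H.~Ho, \emph{Convergence of the free energy of vector spin glasses with non-convex interactions}, arXiv:2609.39307.
\bibitem{JT} A.~Jagannath and I.~Tobasco, \emph{A dynamic programming approach to the Parisi functional}, Proc. Amer. Math. Soc. 144 (2016).
\bibitem{Mou1} J.-C.~Mourrat, \emph{Nonconvex interactions in mean-field spin glasses}, Probab. Math. Phys. 2 (2021).
\bibitem{Mou2} J.-C.~Mourrat, \emph{Free energy upper bound for mean-field vector spin glasses}, Ann. Inst. Henri Poincar\'e Probab. Stat. 59 (2023).
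\bibitem{Pan05} D.~Panchenko, \emph{A question about the Parisi functional}, Electron. Commun. Probab. 10 (2005).
\bibitem{Pan15} D.~Panchenko, \emph{The free energy in a multi-species Sherrington--Kirkpatrick model}, Ann. Probab. 43 (2015).
\bibitem{Tal06} M.~Talagrand, \emph{The Parisi formula}, Ann. of Math. 163 (2006).
\bibitem{Tal11} M.~Talagrand, \emph{Mean Field Models for Spin Glasses, Volume II}, Springer, 2011.
\end{thebibliography}

\end{document}
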